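\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sli}{\mathfrak s}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Volume forms and stability structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
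We show that the periods of a holomorphic form of top degree on a complex projective manifold, of any dimension, are the central charge of a stability structure on the topological Fukaya category of a dense open subset.
The open subset is an iterated fibration by punctured curves, and the stability structure is canonical and varies holomorphically in families.
For curves this is due to Haiden, Katzarkov and Kontsevich.
Our proof uses no classification of objects: we glue stability structures from triangles and then erase the vertices by semistable reduction.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Periods as central charges}

A holomorphic volume form $\Omega$ is expected to define a stability structure, in the sense of Bridgeland~\cite{Br}, on the Fukaya category of the underlying manifold, with central charge $Z(L)=\int_L\Omega$. See \cite{TY,Joyce}, and \cite{Siegel} for Kontsevich's version of the conjecture.
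Haiden, Katzarkov and Kontsevich~\cite{HKK} proved this in complex dimension one and posed the problem of higher dimensions.
Their proof depends on the fact that every indecomposable object is a curve with a local system, and nothing of this kind is available beyond curves.

We extend the existence part of their theorem, for forms of finite volume, to all dimensions.
A \textit{tower} is a variety $U=U_n\to U_{n-1}\to\dots\to U_0=\mathrm{pt}$ in which each map is a fibration by punctured hyperbolic curves.
A \textit{framing} is a choice of nowhere vanishing relative $1$-forms $\theta_k$ on these fibrations. It gives a volume form $\Omega=\theta_1\wedge\dots\wedge\theta_n$.
The topological Fukaya category $\F(U)$ is the Fukaya category of the curve $U_1$ with coefficients in the Fukaya categories of the fibers.
Our main result is the following (Theorem~\ref{thm_main} and Corollary~\ref{cor_all} below).

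\begin{thm*}
Let $U$ be a framed tower of dimension $n$ with $\int_U|\Omega|^2<\infty$.
Then $\F(U)$ has a canonical stability structure with
\[
Z(E)=\int_{[E]}\Omega,
\]
and the support property holds for the full lattice $H_n^{\BM}(U;\mathbb Z)$.
In a family of towers this stability structure varies holomorphically.

Every complex projective manifold with a non-zero holomorphic form $\Omega$ of top degree contains such a tower, with volume form $\Omega$, as a dense Zariski open subset.
\end{thm*}

So every projective Calabi--Yau manifold, and every projective manifold with $p_g>0$, gives a stability structure once a suitable divisor is removed.
Nothing needs to be removed from, for example, a finite cover of $M_{0,n+3}$ with a square integrable Selberg form. There the central charges are Selberg integrals.

As in \cite{HKK}, the Fukaya category is defined by gluing and without Floer theory.
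Sectorial descent~\cite{GPS} leads one to expect that $\F(U)$ is the wrapped Fukaya category of $U$. This comparison is neither proved nor used here.

\subsection{Integrating a family of stability structures}

The inductive step concerns a local system of categories $\C$ on a punctured curve $S$ with a nowhere vanishing holomorphic $1$-form $dz$, together with a holomorphic family of stability structures $\sigma_x$ on $\C$.
We say that $Z_x\,dz$ has a \textit{cone} at a puncture if, roughly, all semistable objects see a positive cone angle there (Subsection~\ref{subsec_cones}).

\begin{thm*}
If $Z_x\,dz$ has a cone at every puncture, then the Fukaya category $\F(S;\C)$ has a canonical stability structure with central charge $\int Z_x\,dz$.
The class of every semistable object is represented by a spectral network in the sense of currents.
\end{thm*}

This is Theorem~\ref{thm_integration} and Corollary~\ref{cor_networks}.
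For local systems on punctured curves it proves the existence of the stability structure conjectured by Haiden--Katzarkov--Simpson~\cite{HKS}.

\subsection{Gluing, erasing, and finite volume}

The proof has three parts.
First, a flat surface is glued from Euclidean triangles, and we show that stability structures with coefficients can be glued from triangles in the same way (Section~\ref{sec_gluing}).
Second, a varying family is nearly constant only on small triangles, so one has to introduce extra vertices, and this changes the category.
The original category is a deformation of the new one, and a version of Langton's algorithm carries the stability structure over to it (Section~\ref{sec_erasing}).
Third, one must show that finite volume forces cones at the punctures.
This requires a sharp bound on how fast masses and phases change in a family of towers, which we prove by induction together with the main theorem (Sections~\ref{sec_integration} and~\ref{sec_main}).
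The bound comes from constructing stability structures for non-holomorphic families as well.

\subsection{Comparison with earlier work}

In dimension at least two, stability structures with period central charges have been known only for special geometries.
These include the threefolds fibered over curves of Bridgeland--Smith~\cite{BS}, the categories of Haiden~\cite{Haiden}, cases accessible through mirror symmetry, and the product forms on $(\mathbb C^*)^n$ of Fan~\cite{Fan}.
Kapota--Solomon~\cite{KaS} give a construction which is conditional on the termination of a geometric process.
For coherent sheaves, Li~\cite{Li} proved existence on all smooth projective varieties, building on Liu's construction for products with a curve~\cite{Liu}.

Several of our tools have predecessors.
Gluing along a semiorthogonal decomposition is due to Collins--Polishchuk~\cite{CP}; see also \cite{EH}. Proposition~\ref{prop_sod} deforms their structure until the gap between phases is arbitrarily small.
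Aravena--Liu--Tevelev~\cite{ALT} construct stability structures on $\C\otimes\Perf(A_n)$ for smooth and proper $\C$, which in our language is the case of a regular polygon with constant coefficients.
Limits in which objects become massless are studied in \cite{BPPW}.
The deformation in Section~\ref{sec_erasing} is a graded form of Seidel's relative Fukaya category~\cite{Seidel}, and the reduction argument adapts \cite{Langton,AP}.

\section{Deformations of stability structures}

We fix notation in Subsection~\ref{subsec_conv} and prove three general lemmas in Subsection~\ref{subsec_lemmas}.
Subsection~\ref{subsec_pencils} introduces the structure which takes the place of a flat metric on a tangent plane.

\subsection{Conventions}\label{subsec_conv}

Fix a field $\mathbb K$.
A \textit{category} is a small $\mathbb K$-linear stable $\infty$-category. Colimits and tensor products are taken without adding summands.

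Let $\cl:K_0(\C)\to\Gamma$ be a surjection to a finitely generated abelian group, and put $\Gamma^\vee=\Hom(\Gamma,\mathbb C)$.
A \textbf{stability structure} $\sigma=(Z,\PP)$, with $Z\in\Gamma^\vee$, is always assumed to have the support property: $\|\cl E\|\le K|Z(E)|$ for semistable $E$.
We write $\tau_{>\psi}$ and $\tau_{\le\psi}$ for the truncations.
If $E$ has Harder--Narasimhan (HN) factors $A_i$ of phases $\phi_i$, then $\phi^\pm(E)$ are the largest and smallest $\phi_i$, and
\[
m_\lambda(E)=\sum_i|Z(A_i)|e^{\lambda\phi_i},\qquad m=m_0 .
\]
The masses $m(E)$ of non-zero objects have a positive lower bound.
For $a\in\Gamma^\vee$ let $\|a\|_\sigma$ be the supremum of $|a(E)|/|Z(E)|$ over semistable $E\neq0$.
A functor \textbf{preserves phases} if it maps $\PP(\phi)$ to $\PP(\phi)$ for all $\phi$.

We use three known results.
\begin{itemize}
\item[(S1)] \cite{Br} The space $\Stab(\C)$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. If $\eta$ is small and $\|Z'-Z\|_\sigma<\sin\pi\eta$, then $\sigma$ deforms to $(Z',\PP')$ with $\PP(\phi)\subset\PP'(\phi-\eta,\phi+\eta)$.
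\item[(S2)] \cite{BMS,Bayer} Let $Q$ be a quadratic form on $\Gamma\otimes\mathbb R$ which is non-negative on $\sigma$-semistable objects. A path starting at $Z$, along which $Q$ is negative definite on the kernel of the central charge, lifts to a path starting at $\sigma$. The form $Q$ stays non-negative on semistable objects.
\item[(S3)] \cite[Proposition 3.3]{Ikeda} For an exact triangle $A\to E\to B$ and $\lambda\in\mathbb R$, one has $m_\lambda(E)\le m_\lambda(A)+m_\lambda(B)$.
\end{itemize}
In the situation of (S1), a $\sigma$-semistable object satisfies
\begin{equation}\label{eq_second}
m'(E)\le(1+O(\eta^2))\,|Z'(E)| .
\end{equation}
Hence along a $C^1$ path $\sigma_s$ the functions $\log m(E)$ and $\pi\phi^\pm(E)$ have speed at most $\|\dot Z_s\|_{\sigma_s}$.
Applying this to the rescaled paths $e^{cs}\sigma_s$, with $c$ large and real or imaginary, gives the following.
\begin{itemize}
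\item[(S4)] Suppose $\dot Z_s(A)/Z_s(A)\in[a,a']+i[b,b']$ for all $\sigma_s$-semistable $A$. Then for every $E\ne0$ the rate of change of $\log m(E)$ lies in $[a,a']$, and that of $\pi\phi^\pm(E)$ lies in $[b,b']$.
\end{itemize}

\subsection{Three lemmas}\label{subsec_lemmas}

\begin{lem}\label{lem_unique}
If $\sigma,\sigma'$ have the same central charge and $\PP(\phi)\subset\PP'[\phi-1,\phi+1]$ for all $\phi$, then $\sigma=\sigma'$.
\end{lem}

\begin{proof}
This is the borderline case of \cite[Lemma 6.4]{Br}.
Passing to orthogonals shows that the hypothesis is symmetric.
Let $E\in\PP(\phi)$ and $A=\tau'_{>\phi}E$. Then $A\in\PP'(\phi,\phi+1]\subset\PP(>\phi-1)$.
Also $A$ is an extension of $E$ by an object of $\PP'(\le\phi-1)\subset\PP(\le\phi)$, so $A\in\PP(\phi-1,\phi]$.
If $A\ne0$, this puts $Z(A)$ in two disjoint half-planes.
So $A=0$, and in the same way $\tau'_{<\phi}E=0$.
\end{proof}

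\begin{lem}\label{lem_kernel}
Let $\Phi$ be an exact functor on $\C$. Suppose that for every $\psi$, the images of $\PP(>\psi)$ and $\PP(\le\psi-1)$ have no non-zero object in common, up to isomorphism.
Then $\sigma$ restricts to a stability structure on $\ker\Phi$.
\end{lem}

\begin{proof}
If $\Phi E=0$, then $\Phi(\tau_{>\psi}E)\cong\Phi(\tau_{\le\psi}E)[-1]$, so both vanish.
\end{proof}

The next lemma converts existence statements into sharp estimates.

\begin{lem}\label{lem_disk}
The ball $\{Z+a:\|a\|_\sigma<1\}$ lifts continuously to $\Stab(\C)$ through $\sigma$.
Conversely, if the disk $\{Z+ua:|u|<1\}$ lifts continuously through $\sigma$, then $\|a\|_\sigma\le1$.
\end{lem}

\begin{proof}
If $\|a\|_\sigma<r<1$, apply (S2) to $Q=r^2|Z|^2-|a|^2-\delta\|\cdot\|^2$ with $\delta$ small. This lifts the segment from $Z$ to $Z+a$, and the lift depends continuously on $a$.

For the converse, let $\sigma_u$ be the lift and $f(u)=\|a\|_{\sigma_u}$, a locally bounded function.
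Suppose $\rho f(0)>1$ for some $\rho<1$, and put $G=\sup_{|u|\le\rho}f(u)(\rho-|u|)>1$.
Choose $u$ and a $\sigma_u$-semistable $E$ such that $gd$ is close to $G$, where $g=|a(E)/Z_u(E)|$ and $d=\rho-|u|$.
Note that $g$ is bounded above and $d$ is bounded below.
Move $u$ by a small distance $h$ to the point $u'$ with $|Z_{u'}(E)|=(1-hg)|Z_u(E)|$.
Since $|a(E)|\le f(u')m_{u'}(E)$, inequality \eqref{eq_second} gives
\[
G\ge f(u')(d-h)\ge gd\,\frac{1-h/d}{(1-hg)(1+Kh^2)},
\]
with $K$ independent of $u$ and $E$.
Now $g-1/d\ge gd-1$ is bounded away from zero. So for a fixed small $h$ the fraction is at least a constant greater than $1$.
Letting $gd\to G$ gives a contradiction.
\end{proof}

\subsection{Pencils}\label{subsec_pencils}

Let $V$ be a real plane with positive basis $e_1,e_2$, and let $v\mapsto\omega_v$ be a real linear map $V\to\Gamma^\vee$.
Put
\[
\mathrm{Area}_\omega(X)=\Im\bigl(\overline{\omega_{e_1}(X)}\,\omega_{e_2}(X)\bigr).
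\]
A \textbf{pencil} on $\C$ is a continuous family of stability structures $\sigma_v$ with central charges $\omega_v$, indexed by the universal cover of $V\setminus0$, such that for some $v$ and some $\delta>0$
\begin{equation}\label{eq_area}
\mathrm{Area}_\omega(X)\ge\delta\|\cl X\|^2\quad\text{for all $\sigma_v$-semistable }X .
\end{equation}

Identify $V$ with $\mathbb C$ in any way compatible with the orientation, and write $\omega=Z\,dz+b\,d\bar z$.
Then $\mathrm{Area}_\omega=|Z|^2-|b|^2$, so $\mathrm{Area}_\omega-\delta\|\cdot\|^2$ is negative definite on $\ker(Z+ub)$ for $|u|\le1$.
From (S2) we obtain the following.
\begin{itemize}
\item A single $\sigma_v$ satisfying \eqref{eq_area} extends to a unique pencil, and then \eqref{eq_area} holds for all $v$.
\item A small perturbation of $\omega$ lifts to a nearby pencil.
\item Pencils correspond to pairs consisting of $\sigma=(Z,\PP)$ and $b$ with $\|b\|_\sigma<1$. Here $\sigma_v$ is $v$ times the deformation of $\sigma$ with central charge $Z+(\bar v/v)b$.
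\end{itemize}
In particular, a half-turn of $v$ raises all phases by $1$.
By \eqref{eq_area} and (S4), the phases $\phi^\pm(X)$ increase with $\arg v$ at a rate which is bounded away from zero, uniformly in $X$.

\section{The topological Fukaya category of a tower}

In this section we recall Fukaya categories of surfaces with coefficients, and then iterate the construction.

\subsection{Surfaces with coefficients}\label{subsec_surfaces}

Let $S$ be a connected oriented surface of finite type, with at least one puncture and $\chi(S)<0$.
Fix a framing of $S$ and a local system of categories $\C$ on it.
An ideal triangulation $\Delta$ gives a diagram of categories, with $\C_e=\C|_e$ for each edge $e$ and $\C_T=\C|_T\otimes\Perf(A_2)$ for each triangle $T$.
For each side $h$ of $T$ lying on $e$ there is a fully faithful functor $F_h:\C_e\to\C_T$.
This diagram is the cosheaf of \cite[Section 3.6]{HKK} tensored with $\C$. Its colimit is the \textbf{Fukaya category} $\F(S;\C)$; compare \cite{DK,HKS,Mamaev}.

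All triangulations of a polygon with $k+1$ sides give the colimit $\C\otimes\Perf(A_k)$, and the space of arc systems is contractible.
So $\F(S;\C)$ is independent of $\Delta$ and is coherently functorial in the framed pair $(S,\C)$.
In particular, a bundle of such pairs gives a local system of categories on its base.
The category is generated by the objects $\gamma\otimes X$, with $\gamma$ a graded arc between punctures and $X\in\C|_\gamma$.

We need the following facts about polygons. They follow from the case $\C=\Perf(\mathbb K)$ by tensoring.

Let $v_j$, $j\in\mathbb Z$, be the graded side vectors of a triangle, ordered by increasing angle, so that $v_{j+1}=v_j+v_{j+2}$.
The corresponding functors satisfy $F_{j+3}=F_j[1]$, there are exact triangles $F_jX\to F_{j+1}X\to F_{j+2}X$, and
\[
\Hom^\bullet(F_jX,F_{j+1}X')=\Hom^\bullet(X,X'),\qquad\Hom^\bullet(F_{j+1}X,F_jX')=0 .
\]
Let $R_j$ be the right adjoint of $F_j$. There are exact triangles
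\begin{equation}\label{eq_rotation}
\Theta Y\longrightarrow\bigoplus_{j=0}^2F_jR_jY\longrightarrow Y,
\end{equation}
where $\Theta$ is the rotation autoequivalence of $\C_T$, with $\Theta F_j=F_{j-1}$.

Let $u$ be a corner of a polygon. Let $e,e'$ be the sides leaving $u$, with $e'$ obtained from $e$ by turning counterclockwise through the polygon.
Then the right adjoint $\mathrm{ev}_u$ of $F_e$ is left adjoint to $F_{e'}$. Its kernel is the category of the polygon with the corner $u$ cut off.

Finally, let $\cl:K_0(\C)\to\Gamma$ be a surjection of local systems.
A \textbf{class map} is a homomorphism $K_0(\F(S;\C))\to H_1^{\BM}(S;\Gamma)$ sending $\gamma\otimes X$ to $\gamma\otimes\cl X$.
It is unique and surjective. Its existence will come out of the proofs.

\subsection{Towers}

A \textbf{family of towers} over a smooth complex variety $B$ is a sequence
\[
U=U_n\to U_{n-1}\to\dots\to U_0=B
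\]
in which each $U_k$ is the complement of a non-empty divisor, finite \'etale over $U_{k-1}$, in a smooth proper family of connected curves over $U_{k-1}$. We require the fibers to have negative Euler characteristic.
A \textbf{framing} consists of nowhere vanishing algebraic relative $1$-forms $\theta_k$ on $U_k\to U_{k-1}$, and we put $\Omega=\theta_1\wedge\dots\wedge\theta_n$.
The family has \textbf{finite volume} if $\Omega$ is square integrable on $U_b$ for almost all $b\in B$.
By Fubini's theorem, the family $U\to U_1$ then has finite volume too.

For $n=0$ put $\F(U_b)=\Perf(\mathbb K)$.
For $n>0$ let $S=(U_1)_b$, framed by $\theta_1$, and put
\[
\F(U_b)=\F\bigl(S;\,x\mapsto\F(U_x)\bigr).
\]
By induction these categories form a local system on $B$.
The Borel--Moore homology of a tower vanishes below its complex dimension, so the Leray spectral sequence gives
\begin{equation}\label{eq_leray}
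H_n^{\BM}(U_b;\mathbb Z)=H_1^{\BM}\bigl(S;H_{n-1}^{\BM}(U_x;\mathbb Z)\bigr).
\end{equation}

\section{Gluing}\label{sec_gluing}

We glue stability structures along a semiorthogonal decomposition in Subsection~\ref{subsec_sod}.
This is applied to one triangle in Subsection~\ref{subsec_triangle}, and to a triangulated surface in Subsection~\ref{subsec_flat}.

\subsection{Semiorthogonal decompositions}\label{subsec_sod}

Let $\mathcal L$ be generated by full stable subcategories $\mathcal X,\mathcal Y$ with $\Hom^\bullet(\mathcal Y,\mathcal X)=0$.
Each $E\in\mathcal L$ lies in a functorial triangle $X\to Y\to E$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. We call $X,Y$ the \textit{components} of $E$.

\begin{prop}\label{prop_sod}
Let $\mathcal X,\mathcal Y$ have stability structures such that $\Hom(\PP_{\mathcal X}(\phi),\PP_{\mathcal Y}(\psi))=0$ for $\phi>\psi$.
For $0<\eps\le1$ there is a unique stability structure $\sigma^\eps$ on $\mathcal L$, with lattice $\Gamma_{\mathcal X}\oplus\Gamma_{\mathcal Y}$, such that
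\[
Z^\eps(E)=Z(Y)-e^{-i\pi\eps}Z(X),\quad \PP_{\mathcal Y}(\phi)\subset\PP^\eps(\phi),\quad\PP_{\mathcal X}(\phi)\subset\PP^\eps(\phi-\eps).
\]
It depends continuously on $\eps$ and on the given stability structures.
The components of $E\in\PP^\eps(\phi)$ satisfy
\begin{gather}
X\in\PP_{\mathcal X}[\phi-1+\eps,\phi],\qquad Y\in\PP_{\mathcal Y}[\phi-1+\eps,\phi],\label{eq_range}\\
\eps\,\bigl(m(X)+m(Y)\bigr)\le|Z^\eps(E)| .\label{eq_apriori}
\end{gather}
\end{prop}

\begin{proof}
1. Suppose that $\sigma^\eps$ exists, and let $E\in\PP^\eps(\phi)$.
For $Y'\in\mathcal Y$ and $X'\in\mathcal X$ we have $\Hom(Y',E)=\Hom(Y',Y)$ and $\Hom(E,X'[1])=\Hom(X,X')$.
This gives the upper bound for $Y$ and the lower bound for $X$ in \eqref{eq_range}.
It follows that the map $Y\to\tau_{<\phi-1+\eps}Y$ vanishes on $X$. So it factors through $E$, and is therefore zero.
Dually, $\tau_{>\phi}X\to X$ factors through $E[-1]$ and is zero.
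This proves \eqref{eq_range}. Uniqueness now follows from Lemma~\ref{lem_unique}.

2. To prove \eqref{eq_apriori}, rotate so that $\phi=0$.
Let the HN factors of $Y$ have masses $y_i$ and phases $-\alpha_i/\pi$, and let those of $X$ have masses $x_j$ and phases $-\beta_j/\pi$. Thus $\alpha_i,\beta_j\in[0,\pi-\pi\eps]$.
For $-1<\psi<0$ there is a triangle $E'\to E\to E''$, in which $E'$ has components $\tau_{>\psi}X,\tau_{>\psi}Y$ and $E''$ has components $\tau_{\le\psi}X,\tau_{\le\psi}Y$.
Since $E'\in\PP^\eps(>\psi)$ and $E''[-1]\in\PP^\eps(\le0)$, we get $E'\in\PP^\eps(-1,0]$. Hence $\Im Z^\eps(E')\le0$, which means
\[
\sum_{\alpha_i<s}y_i\sin\alpha_i\ \ge\ \sum_{\beta_j<s}x_j\sin(\beta_j+\pi\eps)
\]
for all $s$, with equality for $s=\pi$.
Summing by parts against the decreasing function $\cot(s+\pi\eps/2)$ gives
\[
\sum y_i\sin\alpha_i\cot(\alpha_i+\tfrac{\pi\eps}2)-\sum x_j\sin(\beta_j+\pi\eps)\cot(\beta_j+\tfrac{\pi\eps}2)\ge0 .
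\]
Subtract this from $|Z^\eps(E)|=\sum y_i\cos\alpha_i-\sum x_j\cos(\beta_j+\pi\eps)$ to obtain
\[
|Z^\eps(E)|\ge\sin\tfrac{\pi\eps}2\left(\sum\frac{y_i}{\sin(\alpha_i+\pi\eps/2)}+\sum\frac{x_j}{\sin(\beta_j+\pi\eps/2)}\right).
\]
This implies \eqref{eq_apriori}.

3. For $\eps=1$, let $\PP^1(\phi)$ consist of the objects whose components are both semistable of phase $\phi$.
HN filtrations are obtained by truncating both components, and the other axioms are clear.

Given $\sigma^\eps$, consider any deformation of it which moves phases by less than $\eps/2$.
By \eqref{eq_range}, Lemma~\ref{lem_kernel} applies to the two component functors, so the deformation restricts to $\mathcal X$ and to $\mathcal Y$.
By Lemma~\ref{lem_unique} the restrictions are determined by their central charges.
This proves continuity and allows us to decrease $\eps$.
By \eqref{eq_apriori} and (S1), the size of the step depends only on a lower bound for $\eps$. So every $\eps>0$ is reached.
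\end{proof}

\subsection{Triangles}\label{subsec_triangle}

Let $T$ be an affine triangle with a pencil on its tangent plane, and write $\sigma_j=\sigma_{v_j}$.
The source of $F_j$, which is also the target of $R_j$, is given the stability structure $\sigma_j$.

\begin{prop}\label{prop_triangle}
There is a stability structure on $\C_T$ for which all $F_j$ preserve phases and central charges.
It is determined by this property for any two sides, and it depends continuously on the pencil.
For large $\lambda$,
\begin{equation}\label{eq_contract}
\sum_{j=0}^2m_\lambda(R_jY)\le\tfrac32m_\lambda(Y),\qquad
\sum_{j\neq k}m_\lambda(R_jF_kW)\le\tfrac12m_\lambda(W),
\end{equation}
where $j,k\in\{0,1,2\}$.
\end{prop}

\begin{proof}
Passing from $\sigma_j$ to $\sigma_{j+1}$ raises phases by at least some $\kappa>0$ and by less than $1$.
Apply Proposition~\ref{prop_sod} with $\eps=\kappa$ to $\mathcal X=F_0\C$ and $\mathcal Y=F_1\C$, with stability structures $e^{i\pi\kappa}\sigma_0$ and $\sigma_1$.
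Then $F_0$ and $F_1$ preserve phases.

The functor $R_0$ is right adjoint to $F_0$ and left adjoint to $F_1$.
So it maps $\PP(\le\psi-1)$ to $\PP_0(\le\psi-1)$, and $\PP(>\psi)$ to $\PP_1(>\psi)\subset\PP_0(>\psi-1)$.
By Lemma~\ref{lem_kernel} the stability structure restricts to $\ker R_0=F_2\C$.
If $X\in\PP_2(\phi)$, then $F_2X$ is an extension of $F_3X$ by $F_1X$, so its phases lie in $[\phi-1,\phi+1]$.
By Lemma~\ref{lem_unique} the restriction is $\sigma_2$.

In the second sum of \eqref{eq_contract}, the only non-zero term is $m_\lambda(W)$ computed with $\sigma_{k-1}$ in place of $\sigma_k$. It is at most $Ke^{-\lambda\kappa}m_\lambda(W)$.

For the first sum, choose the coordinate $z$ so that $v_j=e^{i\pi j/3}$, and write the pencil as $Z\,dz+b\,d\bar z$.
The pencils $Z\,dz+ub\,d\bar z$, for $u$ in a disk of radius greater than $1$, give a continuous family of stability structures on $\C_T$ with central charges of the form $Z_T+ub_T$.
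By Lemma~\ref{lem_disk}, $\|b_T\|<1$ at $u=0$. So we obtain a pencil on $\C_T$.
Its member at $e^{i\vartheta}$ is the stability structure of the triangle rotated by $\vartheta$, and $\Theta$ carries the member at $1$ to the member at $e^{i\pi/3}$.
Hence $\Theta$ lowers phases by a definite amount and changes masses by a bounded factor.
Thus $m_\lambda(\Theta Y)\le\frac12m_\lambda(Y)$ for large $\lambda$, and we conclude by \eqref{eq_rotation} and (S3).
\end{proof}

\subsection{Flat surfaces with coefficients}\label{subsec_flat}

A \textbf{flat structure} $\omega$ on $(S,\Delta,\C)$ is a pencil on each triangle, such that the two pencils along each edge induce the same stability structure on $\C_e$.
Angles are lifted to $\mathbb R$ using the framing.
The central charges on the edges define the \textit{periods} $Z:H_1^{\BM}(S;\Gamma)\to\mathbb C$.
For $\C=\Perf(\mathbb K)$ this is a triangulated translation surface.

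\begin{thm}\label{thm_gluing}
Let $\omega$ be a flat structure.
Then $\F(S;\C)$ has a class map, and a unique stability structure with central charge $Z$ for which all functors $\C_T\to\F(S;\C)$ preserve phases.
It depends continuously on $\omega$. Moreover:
\begin{enumerate}
\item For every $\eta>0$, each semistable object of phase $\phi$ is the cone of a map $X\to Y$, where $X\in\bigoplus\C_e$ and $Y\in\bigoplus\C_T$ have phases in $[\phi-1-\eta,\phi+\eta]$.
\item The same statements hold for the colimit of some of the triangles along some of their common edges. The functor from this colimit to $\F(S;\C)$ preserves phases.
\end{enumerate}
\end{thm}

\begin{proof}
We open a hole of size $\eps$ at each vertex and then let $\eps$ tend to $0$.

Put $\mathcal X=\bigoplus\C_e$ and $\mathcal Y=\bigoplus\C_T$, and let $\mathcal L$ be the lax colimit of the diagram.
Its objects are pairs $(X,Y)\in\mathcal X\times\mathcal Y$ with a map $F_hX_e\to Y_T$ for each glued side $h$.
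Embed $\mathcal X$ by $X\mapsto(X[-1],0)$ and $\mathcal Y$ by $Y\mapsto(0,Y)$. Then $(X,Y)$ has components $X$ and $Y$.
Since the $F_h$ preserve phases, Proposition~\ref{prop_sod} gives stability structures $\sigma^\eps$ on $\mathcal L$, with masses $m^\eps_\lambda$.

For $W\in\C_e$ let $N_h(W)=(W,F_hW)$, with the identity map at $h$ and the zero map at the other side $h'$ on $e$.
The colimit $\F$ is the quotient of $\mathcal L$ by the thick subcategory $\mathcal N$ generated by these objects.
We write $\overline E$ for the image of $E$ in $\F$.

\medskip
\textit{1. The objects of $\mathcal N$ become massless.}
Let $W$ be semistable of phase $a$. We claim that $N=N_h(W)$ is $\sigma^\eps$-semistable.
Its phases lie in $[a,a+1-\eps]$. Its central charge $(1-e^{-i\pi\eps})Z(W)$ has phase $a+(1-\eps)/2$.
So it suffices to show that the last HN factor $(X',Y')$ of $N$ has phase $\psi\ge a+(1-\eps)/2$.

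Apply \eqref{eq_range} to all HN factors of $N$. It shows that $W\to X'$ and $F_hW\to Y'$ are surjections in the hearts $\PP(\psi-1,\psi]$.
So $F_hX'\to Y'$ is surjective too, $X'\neq0$, and $Z(X')$ has phase $a'\in[a,\psi]$.
The function $\nu=-\Im(e^{-i\pi\psi}Z)$ is non-negative on these hearts. Since $(X',Y')$ has phase $\psi$,
\[
|Z(X')|\sin\pi(\psi-a'+\eps)=\nu(Y')\le\nu(X')=|Z(X')|\sin\pi(\psi-a') .
\]
This gives $\psi-a'\ge(1-\eps)/2$ and proves the claim.

By (S3) it follows that, for all $W$,
\begin{equation}\label{eq_small}
m^\eps_\lambda(N_h(W))\le\pi\eps\,e^{|\lambda|}m_\lambda(W).
\end{equation}
Hence $m_\lambda^\eps\to0$ on $\mathcal N$, and $Z=\lim Z^\eps$ descends to $\F$. Moreover,
\begin{equation}\label{eq_lifts}
\overline E\cong\overline{E'}\quad\Longrightarrow\quad m_\lambda^\eps(E)-m^\eps_\lambda(E')\to0\ \text{ for all }\lambda .
\end{equation}

\textit{2. There is $c>0$, independent of $\eps$, such that $m^\eps(E)<c$ implies $\overline E=0$.}
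We may assume that $E$ is semistable with phase in $[0,1)$.
Fix $\lambda>0$ such that \eqref{eq_contract} holds for all triangles. The constants $K$ below do not depend on $\eps$ or $E$.

For a glued side $h$ let $D_h(E)$ be the fiber of $X_e\to R_hY_T$, and put $D=\bigoplus_hD_h$.
The functor $D_h$ is right adjoint to $N_{h'}$.
Define $E_0=E$ and
\[
E_{n+1}=\mathrm{Cone}\Bigl(\bigoplus_hN_{h'}D_h(E_n)\to E_n\Bigr).
\]
The object $DN_{h'}(W)$ is the direct sum of $W$, placed at $h$, and of the objects $R_kF_{h'}W[-1]$, where $k$ runs over the other glued sides of the triangle of $h'$.
The copies of $W=D_h(E_n)$ cancel $D(E_n)$ in the cone. So $D(E_{n+1})$ is the sum of the objects $R_kF_{h'}D_h(E_n)$.
By \eqref{eq_contract} and \eqref{eq_apriori},
\[
m_\lambda(DE_n)\le2^{-n}m_\lambda(DE)\le2^{-n}K\eps^{-1}m^\eps(E).
\]
Together with \eqref{eq_small}, this gives $m^\eps_\lambda(E_n)\le Km^\eps(E)$ for all $n$.

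Let $X_n,Y_n$ be the components of $E_n$. Each edge carries two sides, so (S3) and \eqref{eq_contract} give
\[
2m_\lambda(X_n)\le m_\lambda(DE_n)+\tfrac32m_\lambda(Y_n),\qquad m_\lambda(Y_n)\le m_\lambda(X_n)+m_\lambda^\eps(E_n).
\]
Hence $m_\lambda(X_n)+m_\lambda(Y_n)\le Km^\eps(E)$ for large $n$.
Masses of non-zero objects of $\mathcal X$ and $\mathcal Y$ are bounded below. So if $m^\eps(E)$ is small enough, all phases of $X_n$ and $Y_n$ are less than $-1$.
Then $E_n\in\PP^\eps(<0)$, and the map $E\to E_n$ is zero. This map is invertible in $\F$, so $\overline E=0$.

\medskip
\textit{3. Monotonicity.}
Let $A\in\PP^\eps(\phi)$, and let the HN factors of its component $X$ have masses $x_j$ and phases $\phi-\beta_j/\pi$. Then
\[
\frac{d}{d\eps}|Z^\eps(A)|=\pi\sum x_j\sin(\beta_j+\pi\eps)\ge0 .
\]
Put $d(A)=|Z^\eps(A)|-\Re(e^{-i\pi\phi}Z(A))$. By \eqref{eq_apriori},
\[
0\le d(A)=\sum x_j\bigl(\cos\beta_j-\cos(\beta_j+\pi\eps)\bigr)\le\eps\frac{d}{d\eps}|Z^\eps(A)|+\pi^2\eps|Z^\eps(A)| .
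\]
Now fix any $E\in\mathcal L$. The function $m^\eps(E)$ is locally Lipschitz in $\eps$.
By (S3) and \eqref{eq_second}, $m^{\eps-h}(E)\le\sum_A|Z^{\eps-h}(A)|+O(h^2)$, where $A$ runs over the $\sigma^\eps$-factors of $E$.
So $\frac d{d\eps}m^\eps(E)\ge\sum_A\frac d{d\eps}|Z^\eps(A)|$ almost everywhere.
Thus $m^\eps(E)$ decreases to a limit $m^0(E)\ge|Z(E)|$ as $\eps\to0$.
Since the derivative is integrable, there is a sequence $\eps_k\to0$ along which
\begin{equation}\label{eq_defect}
\sum_Ad(A)\to0 .
\end{equation}

\textit{4. The limit.}
Call $E\in\mathcal L$ \textit{$(\phi,\eta)$-calibrated} if its components have phases in $[\phi-1-\eta,\phi+\eta]$ and
\[
m^0(E)\le\Re(e^{-i\pi\phi}Z(E))+\eta .
\]
Let $\PP(\phi)\subset\F$ consist of the objects which have a $(\phi,\eta)$-calibrated lift for every $\eta>0$.
By Step~2, a non-zero object of $\PP(\phi)$ has central charge in $\mathbb R_{\ge c}\,e^{i\pi\phi}$.

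Let $A$ be $(\phi,\eta)$-calibrated and $B$ be $(\psi,\eta)$-calibrated, with $\phi>\psi$.
We claim that $\Hom(\overline A,\overline B)=0$ if $\eta$ is small in terms of a lower bound for $\phi-\psi$.
A morphism is represented by a map $A\to B'$ with $\overline{B'}\cong\overline B$.
The $\sigma^\eps$-factors $B_i$ of $B$ have phases $\phi_i\in[\psi-1-\eta,\psi+1+\eta]$, and as $\eps\to0$,
\[
\sum|Z^\eps(B_i)|\bigl(1-\cos\pi(\phi_i-\psi)\bigr)\le\eta+o(1).
\]
So all but an arbitrarily small amount of the mass of $B$ has phase close to $\psi$.
The same holds for $B'$ by \eqref{eq_lifts}, because the phases stay bounded and the functions $e^{\lambda\phi}$ span a dense space of continuous functions on any compact interval.
Put $\chi=(\phi+\psi)/2$. For small $\eps$ the object $\tau_{>\chi}B'$ has mass less than $c$, and likewise $\tau_{\le\chi}A$. Both vanish in $\F$ by Step~2.
The composition $\tau_{>\chi}A\to A\to B'\to\tau_{\le\chi}B'$ is zero, which proves the claim.

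To construct HN filtrations, fix $E$ and take $\eps_k$ as in \eqref{eq_defect}.
The $\sigma^{\eps_k}$-factors of $E$ of mass at least $c$ are bounded in number and have bounded phases.
Pass to a subsequence along which these phases converge, and let $\phi_1>\dots>\phi_r$ be the distinct limits.
Let $E_{k,j}$ be the $\sigma^{\eps_k}$-truncation of $E$ to $[\phi_j-\eta_k,\phi_j+\eta_k]$, where $\eta_k\to0$ slowly.
All remaining factors vanish in $\F$, so $\overline E$ has a filtration with factors $\overline{E_{k,1}},\dots,\overline{E_{k,r}}$.
By \eqref{eq_range} and Step~3, $E_{k,j}$ is $(\phi_j,o(1))$-calibrated.
The claim above, and the usual uniqueness argument for HN filtrations, show that $\overline{E_{k,j}}$ is independent of $k$ for large $k$.
So it lies in $\PP(\phi_j)$. Thus $\PP$ is a slicing, and statement~1 holds.

We also have
\begin{equation}\label{eq_limsup}
m_\lambda(\overline E)=\limsup_{\eps\to0}m^\eps_\lambda(E).
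\end{equation}
The inequality $\le$ is seen along the sequence $\eps_k$.
For the other inequality, note that the right side depends only on $\overline E$, is subadditive, and equals $|Z|e^{\lambda\phi}$ on $\PP(\phi)$.

\medskip
\textit{5. Support property and continuity.}
The group $H_1^{\BM}(S;\Gamma)$ is the colimit of the lattices of the edges and triangles.
Pencils can be perturbed, so there is $r>0$ such that, for $\|\alpha\|<2r$, the map $Z+\alpha$ is the period map of a nearby flat structure.
For each $\eps$ this gives a continuous family $\sigma^\eps(\alpha)$ with central charges $Z^\eps+\alpha^\eps$, where $\alpha^\eps(E)=\alpha(Y)-e^{-i\pi\eps}\alpha(X)$.
By Lemma~\ref{lem_disk},
\[
\|\beta^\eps\|_{\sigma^\eps(\alpha)}\le\|\beta\|/r\qquad\text{for all $\beta$, all $\eps$, and }\|\alpha\|<r .
\]
Letting $\eps\to0$ gives $|\beta(E)|\le\|\beta\|\,m^0(E)/r$.
So the class map is well defined on $\F$, and the support property holds.
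The same bound shows that $\log m_\lambda^\eps(E)$ is Lipschitz in $\alpha$ with constant $(1+|\lambda|)/r$.
By \eqref{eq_limsup}, so is $\log m_\lambda(\overline E)$. Taking $\lambda=0$ and $\lambda\to\pm\infty$ proves continuity.

Uniqueness follows from statement~1 and Lemma~\ref{lem_unique}.
The whole proof applies to a subdiagram.
Its lax colimit is the subcategory of $\mathcal L$ on which the other components vanish, and $\sigma^\eps$ restricts to it by \eqref{eq_range} and Lemma~\ref{lem_kernel}.
So calibrated objects remain calibrated in $\mathcal L$, which proves statement~2.
\end{proof}

\begin{lem}\label{lem_flip}
Let two triangulations differ by a flip in a quadrilateral.
Two flat structures on them which agree on its four sides and on all other triangles give the same stability structure.
\end{lem}

\begin{proof}
Give the quadrilateral the stability structure coming from the first triangulation.
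By Theorem~\ref{thm_gluing}, it suffices to show that the inclusion of each triangle $T$ of the second triangulation preserves phases.
We have $\C_T=\ker\mathrm{ev}_u$, where $u$ is the fourth corner. Let $e,e'$ be the sides at $u$.
By adjunction, $\mathrm{ev}_u$ maps $\PP(\le\psi-1)$ to $\PP_e(\le\psi-1)$ and $\PP(>\psi)$ to $\PP_{e'}(>\psi)$.
Since $e,e'$ are sides of one triangle of the second flat structure,
\begin{equation}\label{eq_convex}
\PP_{e'}(>\psi)\subset\PP_e(>\psi-1).
\end{equation}
By Lemma~\ref{lem_kernel} the stability structure restricts to $\C_T$.
Two sides of $T$ preserve phases, so the restriction is the one given by Proposition~\ref{prop_triangle}.
\end{proof}

Note that \eqref{eq_convex}, and hence the argument, also holds if the angle at $u$ is a straight angle within one pencil.

\section{Erasing marked points}\label{sec_erasing}

Let $Q\subset S$ be a finite set. In this section we pass from flat structures on $S\setminus Q$ to stability structures on $\F(S;\C)$.
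Subsection~\ref{subsec_degeneration} constructs a degeneration of $\F(S;\C)$, and Subsection~\ref{subsec_langton} proves semistable reduction for it.
In Subsection~\ref{subsec_subdivision} we show that the result is unchanged by subdivision.

\subsection{A degeneration}\label{subsec_degeneration}

A \textbf{slit system} $\sli$ consists of disjoint arcs $\sli_p$ joining the points $p\in Q$ to punctures of $S$.
In this subsection, modules carry an additional $\mathbb Z$-grading, called weight, with shift functor $(1)$.
Let $\mathrm{Gr}$ be the category of perfect complexes of weight-graded vector spaces.
Let $\C^\sli$ be the local system $\C\otimes\mathrm{Gr}$ on $S\setminus Q$, reglued along the slits by $(-1)$ as one goes counterclockwise around each $p$. Put
\[
\K_0=\F(S\setminus Q;\C^\sli).
\]
This is the Fukaya category of an infinite cyclic cover of $S\setminus Q$, with deck transformation $(1)$.

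\begin{lem}\label{lem_degeneration}
There are a category $\K$ with an autoequivalence $(1)$, a natural map $q:E(-1)\to E$, a functor $j^*:\K\to\F(S;\C)$, and a functor $i^*:\K\to\K_0$ with right adjoint $i_*$, with the following properties.
\begin{enumerate}
\item The functors $i^*,i_*$ commute with $(1)$. The unit and counit lie in exact triangles
\[
E(-1)\xrightarrow{q}E\to i_*i^*E,\qquad X(-1)[1]\to i^*i_*X\to X .
\]
\item The functor $j^*$ is a Verdier quotient, $j^*i_*=0$, and $\Hom(j^*E,j^*E')=\varinjlim_n\Hom(E,E'(n))$.
\item The category $\K$ is generated by subcategories $\mathcal E(n)$, $n\in\mathbb Z$, which are weight shifts of each other. For $n<n'$,
\[
\Hom^\bullet(\mathcal E(n'),\mathcal E(n))=0=\Hom^\bullet(i^*\mathcal E(n'),i^*\mathcal E(n)).
\]
\item The category $\mathcal E(0)$ is generated by objects $\gamma\otimes X$, with $\gamma$ an arc between punctures of $S$ which avoids the slits. The functors $i^*,j^*$ send these to the objects of the same name.
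\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $S\setminus Q$ using the slits $\sli_p$ and the loops $b_p$ which enclose them.
Let $\mathcal E$ be the colimit, with coefficients $\C$, over the triangles outside these loops.
Put $\mathcal B=\bigoplus_p\C_p$. The loops give a functor $\mathcal B\to\mathcal E$.
Killing one side of a triangle identifies the other two, so $\F(S;\C)=\mathcal E\sqcup_{\mathcal B}0$.

Give $q$ weight $1$, and put $\Lambda=\mathbb K\otimes^{L}_{\mathbb K[q]}\mathbb K$.
Let $\mathrm{Coh}\,\Lambda$ be the category of graded $\Lambda$-modules generated by the $\mathbb K(n)$.
Their Ext-algebra is free on one generator $\zeta:\mathbb K\to\mathbb K(-1)[2]$, and $\Lambda$ is the fiber of $\zeta$.
The self-folded triangle inside $b_p$ has the same description. It is generated by $\sli_p$, the morphism $\zeta$ is a full turn around $p$, and $b_p$ is the fiber of $\zeta$.
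The full turn has degree $2$ because the framing extends over $p$.
Hence $\K_0$ is the second of the following pushouts, and we define $\K$ to be the first:
\begin{align*}
\K&=\bigl(\mathcal E\otimes\Perf\,\mathbb K[q]\bigr)\sqcup_{\mathcal B\otimes\Perf\,\mathbb K[q]}\bigl(\mathcal B\otimes\mathrm{Gr}\bigr),\\
\K_0&=\bigl(\mathcal E\otimes\mathrm{Gr}\bigr)\sqcup_{\mathcal B\otimes\mathrm{Gr}}\bigl(\mathcal B\otimes\mathrm{Coh}\,\Lambda\bigr).
\end{align*}
The right-hand maps are extension of scalars along $\mathbb K[q]\to\mathbb K$ and $\mathbb K\to\Lambda$.

On categories of all modules, the second diagram is the base change of the first along $\mathbb K[q]\to\mathbb K$.
Extension and restriction of scalars give an adjunction between the two diagrams.
The triangles in~1 come from $\mathbb K[q](-1)\to\mathbb K[q]\to\mathbb K$ and $\mathbb K(-1)[1]\to\Lambda\to\mathbb K$, and are natural in the diagram.
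Both functors preserve the small categories displayed above, so the adjunction and the triangles pass to the pushouts.

Inverting $q$ commutes with pushouts and turns $\K$ into $\mathcal E\sqcup_{\mathcal B}0$. This gives~2.
Let $\mathcal E(n)$ be generated by the image of $\mathcal E\otimes\mathbb K[q](n)$. These subcategories generate $\K$ and satisfy~4.
The three categories in the diagram for $\K$ are generated by categories with morphisms of non-negative weight, and this property passes to the pushout.
This gives the first vanishing in~3. The second follows from it by adjunction and~1.
\end{proof}

\subsection{Semistable reduction}\label{subsec_langton}

Let $\omega$ be a flat structure on $(S\setminus Q,\Delta,\C)$.
Taking the direct sum over all weights gives a flat structure with coefficients $\C^\sli$ and the same $\Gamma$.
Theorem~\ref{thm_gluing} gives a stability structure $(Z,\PP_0)$ on $\K_0$, which is invariant under $(1)$.
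By Lemma~\ref{lem_degeneration}, the class of any $i^*E$ lies in the subgroup $H_1^{\BM}(S;\Gamma)$ of $H_1^{\BM}(S\setminus Q;\Gamma)$.

\begin{thm}\label{thm_erasing}
The formula $\cl(j^*E)=\cl(i^*E)$ defines a class map on $\F(S;\C)$.
The periods of $\omega$ and the subcategories
\[
\PP(\phi)=\{j^*E: i^*E\in\PP_0(\phi)\}
\]
form a stability structure $\sigma(\omega,\Delta,\sli)$, which depends continuously on $\omega$.
For all $E\in\K$ and all $\lambda$,
\begin{equation}\label{eq_semicont}
m_\lambda(j^*E)\le m_\lambda(i^*E).
\end{equation}
\end{thm}

\begin{proof}
1. Let $i^*E\in\PP_0(\phi)$ and $i^*E'\in\PP_0(\psi)$. There are exact triangles
\[
\Hom^\bullet(E,E'(n-1))\to\Hom^\bullet(E,E'(n))\to\Hom^\bullet(i^*E,i^*E'(n)).
\]
If $\phi>\psi$, then $\Hom(E,E'(n))$ is independent of $n$. It vanishes for $n\ll0$, so $\Hom(j^*E,j^*E')=0$.
If $E'=E$, the maps $q$ are injective in degree zero, so $j^*E\neq0$ unless $E=0$.

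2. Let $E$ be arbitrary. Consider the objects of $\K_0$ with mass at most $m(i^*E)$ and phases in $[\phi^-(i^*E),\phi^+(i^*E)]$.
By the support property, there are only finitely many possibilities for the classes and phases of their HN factors.

Suppose $i^*E$ is not semistable. Choose $\psi$ between its extreme phases, and not congruent modulo $\mathbb Z$ to any of these finitely many phases.
Put $A=\tau_{>\psi}i^*E$ and $B=\tau_{\le\psi}i^*E$, and let $E'$ be the fiber of $E\to i_*B$.
Then $j^*E'\cong j^*E$. The octahedral axiom for $i^*E\to i^*i_*B\to B$ gives a triangle
\[
B(-1)\to i^*E'\to A\xrightarrow{\partial}B(-1)[1].
\]
So passing from $E$ to $E'$ preserves the class and does not increase any $m_\lambda$.

Let $\ell$ be the sum of $|\Im(e^{-i\pi\psi}Z)|$ over the HN factors.
This is the sum of a positive additive function over the cohomology objects for the heart $\PP_0(\psi,\psi+1]$.
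The object $A$ has cohomology in degrees $\le0$, and $B(-1)[1]$ has cohomology in degrees $\ge0$.
So if $\partial\ne0$, then $H^0(\partial)\ne0$, and $\ell$ drops by twice its value on the image.
Since $\ell$ takes finitely many values, repeating the modification gives $\partial=0$ from some point on.
We obtain fixed objects $A\in\PP_0(>\psi)$ and $B\in\PP_0(\le\psi)$, and objects $E_n\in\K$ for $n\ge1$, with
\[
j^*E_n\cong j^*E,\qquad i^*E_n\cong A\oplus B(-n).
\]

3. Since $A$ and $B(-1)$ are summands of $i^*E_1$, there is $N$ such that $A$ and $B$ lie in the thick subcategory generated by the $i^*\mathcal E(k)$ with $|k|\le N$.
Take $n>2N$.
By Lemma~\ref{lem_degeneration} there is a triangle $\widetilde A\to E_n\to\widetilde B$, with $\widetilde A$ generated by the $\mathcal E(k)$ for $k\ge-N$, and $\widetilde B$ by those for $k<-N$.
The corresponding decomposition in $\K_0$ is unique, so $i^*\widetilde A\cong A$ and $i^*\widetilde B\cong B(-n)$.

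Fewer phases are available to $\widetilde A$ and to $\widetilde B$ than to $E$.
By induction, $j^*E$ has a filtration with factors $j^*E^k$, where the $i^*E^k$ are semistable of decreasing phases, and
\[
\sum\cl(i^*E^k)=\cl(i^*E),\qquad\sum m_\lambda(i^*E^k)\le m_\lambda(i^*E).
\]
By Step~1 this is an HN filtration. If $j^*E=0$ it has no non-zero factors, so the class map is well defined.
The support property is inherited from $\K_0$, and \eqref{eq_semicont} holds.
Finally, \eqref{eq_semicont} shows that masses and phases on $\F(S;\C)$ move by no more than they do on $\K_0$. This gives continuity.
\end{proof}

\subsection{Subdivision}\label{subsec_subdivision}

From now on triangulations are simplicial.
We will often use that a continuous path of stability structures with constant central charge is constant.

\begin{prop}\label{prop_subdivision}
Let $\Delta'$ be a linear subdivision of $\Delta$, with the flat structure induced by $\omega$.
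Let $\sli'$ be a slit system for its vertices which extends $\sli$.
Then $\sigma(\omega,\Delta',\sli')=\sigma(\omega,\Delta,\sli)$.
\end{prop}

\begin{proof}
1. Any two triangulations of a planar point set are related by flips~\cite{Lawson}.
By Lemma~\ref{lem_flip}, $\sigma(\omega,\Delta',\sli')$ therefore depends only on the new vertices and on $\sli'$.

2. It does not change when a new vertex $p$ moves, with the slits carried along by an isotopy.
While $p$ stays inside a triangle or an edge of $\Delta$, this follows from continuity.

Suppose that $p$ lies on an edge of $\Delta$ and is about to leave it.
By Step~1 we may assume that $\Delta'$ is obtained from a triangulation without $p$ by splitting two triangles $uwx$ and $uwy$ at $p\in uw$.
Move $p$ slightly into $uwx$. Keep the combinatorics, and assign to each edge the integral of $\omega$ along it.
This is a small deformation of the flat structure with the same periods on $S$.
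Flipping the edge $py$ to $uw$ now gives a linear subdivision of $\Delta$ again, and Lemma~\ref{lem_flip} applies.

3. It remains to remove the new vertices, one at a time.
Let $\sigma^+$ and $\sigma$ be the stability structures with and without the vertex $p$. Let $\K^+,\K_0^+$ and $\K,\K_0$ be the corresponding categories.
By Step~2 we can pull $p$ along its slit towards a puncture $o$.
So we may assume that $p$ lies on an edge $ov$ of the triangulation without $p$, that its slit is the segment $po$, and that the two triangles along $ov$ are split at $p$.
We let $p$ tend to $o$ along the edge, which does not change $\sigma^+$.

Define $\K'$ and $\K_0'$ like $\K^+$ and $\K_0^+$, but with the summand $\C_p$ omitted from $\mathcal B$.
Their quotients by the objects supported on the loop $b_p$ are $\K$ and $\K_0$.
There are also functors $\K'\to\K^+$ and $\Psi:\K_0'\to\K_0^+$. All these functors are compatible with $i^*$ and $j^*$.
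For $A\in\K_0'$ put
\[
M_\lambda(A)=\limsup_{p\to o}m_\lambda(\Psi A).
\]
This function is subadditive.
It vanishes on objects supported on $b_p$, because they are extensions of objects on the shrinking edge $po$.
So $M_\lambda$ descends to $\K_0$.
It agrees with $m_\lambda$ on the objects coming from any one triangle.
For the two split triangles this follows from the remark after Lemma~\ref{lem_flip}, applied to the straight angle at $p$.

Let $E\in\K$ with $i^*E\in\PP_0(\phi)$, and write $i^*E$ as the cone of $X\to Y$ as in Theorem~\ref{thm_gluing}.
Lift $E$ to $\K'$ and apply \eqref{eq_semicont} for $\sigma^+$ to its image in $\K^+$. For all $\lambda$ we get
\[
m_\lambda^+(j^*E)\le M_\lambda(i^*E)\le e^\lambda m_\lambda(X)+m_\lambda(Y).
\]
Letting $\lambda\to\pm\infty$ shows that the $\sigma^+$-phases of $j^*E$ lie in $[\phi-1-\eta,\phi+1+\eta]$.
Since $\eta$ is arbitrary, Lemma~\ref{lem_unique} gives $\sigma^+=\sigma$.
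\end{proof}

\section{Integration over a curve}\label{sec_integration}

In this section $S$ is a punctured Riemann surface, framed by a nowhere vanishing holomorphic $1$-form $dz$.
After defining cones in Subsection~\ref{subsec_cones}, we integrate smooth families of pencils in Subsection~\ref{subsec_integration}.
Subsection~\ref{subsec_calibration} deduces a sharp bound for periods in terms of mass.

\subsection{Cones}\label{subsec_cones}

Consider a continuous family of pencils on $(T_xS,\C_x)$ whose central charges form a smooth closed $1$-form $\omega$ with values in $\Gamma^\vee$.
A holomorphic family of stability structures gives an example, with $\omega=Z_x\,dz$.

Let $t=e^s$ be a local coordinate at a puncture.
We say that $\omega$ has a \textbf{cone} there if two conditions hold.
First, near the puncture $\omega=Z_s\,ds$ comes from a holomorphic family $\sigma_s$.
Second, there are $0<\delta<\delta'$ such that
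\begin{equation}\label{eq_cone}
\operatorname{dist}\bigl(Z_s'(X)/Z_s(X),\,[\delta,\delta']\bigr)\to0\quad\text{as }t\to0,
\end{equation}
uniformly for $\sigma_s$-semistable $X$.
For a flat surface, $2\pi Z_s'/Z_s$ tends to the cone angle.
We call $\omega$ \textbf{admissible} if it has a cone at every puncture.

Let $\Re s$ be so negative that the distance in \eqref{eq_cone} stays below a small $\eta$.
Let $X$ be $\sigma_s$-semistable and $r>0$.
By (S4), the $\sigma_{s-r}$-phases of $X$ are within $\eta r/\pi$ of its $\sigma_s$-phase, and
\begin{equation}\label{eq_decay}
e^{-2\delta'r}|Z_s(X)|\le m_{s-r}(X)\le e^{-\delta r/2}|Z_s(X)|,
\end{equation}
where $m_{s-r}$ denotes the mass for $\sigma_{s-r}$.
So $\Pi_s=\int_0^\infty Z_{s-r}\,dr$ converges and is a primitive of $\omega$ near the puncture. In particular $\omega$ has periods on $H_1^{\BM}(S;\Gamma)$.
Moreover,
\[
\left|\frac{\Pi_s(X)}{Z_s(X)}\right|\le\frac2\delta,\qquad
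\Re\frac{\Pi_s(X)}{Z_s(X)}\ge\int_0^\infty\bigl(e^{-2\delta'r}-\eta re^{-\delta r/2}\bigr)dr\ge\frac1{4\delta'} .
\]
By \eqref{eq_area}, the pair $(\Pi,\omega_v)$ therefore spans a pencil containing $\sigma_v$.
This holds for all tangent vectors $v$ near the puncture which are within a fixed small angle of the counterclockwise direction along $|t|=\mathrm{const}$.

\subsection{The stability structure}\label{subsec_integration}

\begin{thm}\label{thm_integration}
An admissible $\omega$ determines a class map and a canonical stability structure $\sigma(\omega)$ on $\F(S;\C)$, whose central charge is given by the periods of $\omega$.
It is continuous in families of data $(S,dz,\C,\omega)$ in which \eqref{eq_cone} holds locally uniformly.
\end{thm}

\begin{proof}
1. Cut off each puncture along a small closed polygon. We take its sides straight for $dz$, and so nearly tangent to the circles $|t|=\mathrm{const}$ that $(\Pi,\omega_v)$ is a pencil along them.
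Let $S_0$ be the remaining compact surface.
Triangulate $S_0$ by small straight triangles with angles bounded below, and join the boundary vertices radially to the punctures. Call the resulting triangulation $\Delta$.

Assign to each edge the integral of $\omega$. Since $\omega$ is closed, this defines a linear map on the tangent plane of each triangle.
On a triangle in $S_0$, this map is close to $\omega_x$.
On a triangle at a puncture with outer edge $xx'$, it sends a positive basis to $\Pi(x)$ and $(\Pi(x')-\Pi(x))/|x'-x|$, and this pair is close to $(\Pi,\omega_v)$.
So if $\Delta$ is fine enough, these maps lift to nearby pencils, which agree along the edges by (S1).
We obtain a flat structure $\omega_\Delta$ with the same periods on $S$ as $\omega$.
Choose a slit system $\sli$ and put $\sigma(\omega)=\sigma(\omega_\Delta,\Delta,\sli)$.

A given choice of $S_0$, $\Delta$ and $\sli$ extends to nearby members of a family.
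So continuity follows from Theorem~\ref{thm_erasing} once we know that the choices do not matter.

2. We need an extension property of slit systems.
Suppose slit systems on $Q_1$ and $Q_2$ induce isotopic systems on $Q_1\cap Q_2$. Then there is a slit system on $Q_1\cup Q_2$ which induces both, up to isotopy.
Indeed, by moving the points along their slits, we can view a slit system as a braid from a configuration on small circles around the punctures to the given points.
By homotopy lifting, the two braids can be made to agree on their common strands. The other strands are then disjoint after a small perturbation.

3. Fix $S_0$ and a finite set $c\subset\partial S_0$ containing the corners.
Let $\Delta_1,\Delta_2$ be fine triangulations whose common vertices in $S$ are exactly $c$, with slit systems which agree on $c$.
Choose a common linear subdivision on $S_0$, and join its boundary vertices to the punctures.
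By Step~2 it has a slit system inducing both given ones.
On each of its triangles, $\omega_{\Delta_1}$ and $\omega_{\Delta_2}$ are close to the same pencil.
So the straight path between them consists of flat structures, and it has constant periods on $S$.
By Proposition~\ref{prop_subdivision} and continuity, $\Delta_1$ and $\Delta_2$ give the same stability structure.
Comparing any two triangulations with a third one in general position, we see that $\sigma(\omega)$ depends at most on $S_0$ and the slits of $c$.

4. By continuity, $\sigma(\omega)$ does not change when the points of $c$ move, carrying along the polygon and the slits.
Any two of our polygons can be deformed into each other after adding points to $c$, since they are graphs of small slope over the circle.

To remove the dependence on the slits, take a polygon with short sides, and let $c=c_1\sqcup c_2$ consist of its corners and the midpoints of its sides.
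By Step~3, $\sigma(\omega)$ depends only on the slits of $c_1$.
Now deform the polygon until all its corners lie in $c_2$. This shows that $\sigma(\omega)$ depends only on the slits of $c_2$.
By Step~2 the two sets of slits can be prescribed independently, so $\sigma(\omega)$ depends on neither.
\end{proof}

\subsection{Calibration}\label{subsec_calibration}

In this subsection $\omega=Z_x\,dz$ is admissible and comes from a holomorphic family $\sigma_x$.

\begin{prop}\label{prop_calibration}
Let $\alpha=a\,dz+b\,d\bar z$ be a smooth closed $1$-form with values in $\Gamma^\vee$. Suppose that
\[
|a_x(X)|+|b_x(X)|\le|Z_x(X)|
\]
for all $x\in S$ and all $\sigma_x$-semistable $X$.
Then $\bigl|\int_{\cl E}\alpha\bigr|\le m(E)$ for all $E\in\F(S;\C)$.
\end{prop}

\begin{proof}
By \eqref{eq_decay}, radial integration gives a primitive $\Pi'$ of $\alpha$ near each puncture, with $|\Pi'_s(X)|\le\frac2\delta|Z_s(X)|$ for semistable $X$.
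Near the punctures replace $\alpha$ by $d(\chi\Pi')$, where $\chi$ decreases slowly from $1$ to $0$ as $\Re s\to-\infty$.
This does not change the periods, and it weakens the hypothesis by a factor arbitrarily close to $1$.
So we may assume that $\alpha$ has compact support.

Let $|u|<1$. For all $u'$ in a disk of radius greater than $1$, the central charge $Z_x+ua_x+u'ub_x$ lies in the unit ball of $\sigma_x$.
By the first part of Lemma~\ref{lem_disk} this disk lifts. By the second part, $\|ub_x\|<1$ at its center.
So $\omega+u\alpha$ is a family of pencils, and it is admissible.
Theorem~\ref{thm_integration} gives a continuous disk of stability structures $\sigma(\omega+u\alpha)$.
Applying Lemma~\ref{lem_disk} to this disk proves the proposition.
\end{proof}

A spectral network of phase $\phi$ is a balanced graph whose edges carry semistable objects $X$ and run in the directions $v$ for which $\omega_v(X)$ has phase $\phi$~\cite{HKS}.
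We obtain such networks as currents.
Let $\mathcal W\subset TS\otimes\Gamma$ be the closure of the set of $v\otimes\cl X$ with $X$ semistable and $|\omega_v(X)|=1$.

\begin{cor}\label{cor_networks}
Let $E\in\F(S;\C)$ be semistable of phase $\phi$.
Then there is a positive measure $\nu$ on $\mathcal W$, supported where $\omega=e^{i\pi\phi}$ and of total mass at most $|Z(E)|$, such that $\int\alpha\,d\nu=\int_{\cl E}\alpha$ for all closed $\alpha$ with compact support.
\end{cor}

\begin{proof}
Consider the real closed forms which are bounded on $\mathcal W$, with the supremum norm.
By Proposition~\ref{prop_calibration}, integration over $\cl E$ has norm $|Z(E)|$, and this norm is attained at $\Re(e^{-i\pi\phi}\omega)$.
The Hahn--Banach theorem represents the functional by a measure of the same norm on the Stone--\v Cech compactification of $\mathcal W$.
Using the symmetry $v\mapsto-v$, we can make this measure positive. It is then supported where $\omega=e^{i\pi\phi}$.
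Since $\mathcal W$ is proper over $S$, its restriction to $\mathcal W$ has the required property.
\end{proof}

\section{Volume forms in all dimensions}\label{sec_main}

In Subsection~\ref{subsec_statement} we state the main theorem together with the estimate which drives the induction.
Subsection~\ref{subsec_volume} contains the only use of finite volume. The proof is completed in Subsection~\ref{subsec_proof}.

\subsection{Statement of the main theorem}\label{subsec_statement}

Let $U\to B$ be a framed family of towers, and let $\xi$ be a holomorphic tangent vector at $b\in B$.
A \textbf{lift} of $\xi$ is a sequence of smooth $(1,0)$-vector fields $V_k$ of $U_k$ along $(U_k)_b$, with $V_0=\xi$ and with $V_k$ projecting to $V_{k-1}$.
If $w$ is a local equation for a puncture of $U_k\to U_{k-1}$, we require $V_k(\log w)$ to be bounded near that puncture on each fiber.

On the fibers of $U_k\to U_{k-1}$, write the Lie derivative as
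\[
L_{V_k}\theta_k=d_k\,\theta_k+\mu_k\,\overline{\theta_k}.
\]
In local coordinates with $\theta_k=dz$ and $V_k=V_{k-1}+v\,\partial_z$, we have $d_k=\partial_zv$ and $\mu_k=\partial_{\bar z}v$.
Define functions on $U_b$ by
\[
\operatorname{div}V=\sum_kd_k,\qquad|\mu|=\sum_k|\mu_k| .
\]

\begin{thm}[Main Theorem]\label{thm_main}
Let $U\to B$ be a framed family of towers of relative dimension $n$ and finite volume.
\begin{enumerate}
\item Each $\F(U_b)$ has a surjective class map to $H_n^{\BM}(U_b;\mathbb Z)$ and a canonical stability structure $\sigma_b$ with $Z_b(E)=\int_{\cl E}\Omega$.
\item The family $\sigma_b$ is holomorphic. It thus defines a holomorphic map from the universal cover of $B$ to $\Stab(\F(U_b))$ which is equivariant for the monodromy.
\item Let $V$ be a lift of $\xi$ with $|\operatorname{div}V-c|+|\mu|\le\rho$ on $U_b$, for constants $c\in\mathbb C$ and $\rho>0$. Then every $\sigma_b$-semistable $E\neq0$ satisfies
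\[
\left|\frac{\xi Z(E)}{Z_b(E)}-c\right|\le\rho .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor_all}
Let $M$ be a connected complex projective manifold of dimension $n\ge1$, and let $0\ne\Omega\in H^0(M,K_M)$.
Then $M$ has a dense Zariski open subset $U$ which is a framed tower with volume form $\Omega$.
For every such $U$, the periods of $\Omega$ are the central charge of a stability structure on $\F(U)$.
\end{cor}

\begin{proof}
We follow Artin~\cite{Artin}.
Choose a transcendence basis $x_1,\dots,x_n$ of $\mathbb C(M)$. Let $U_k$ be a smooth model of the algebraic closure of $\mathbb C(x_1,\dots,x_k)$ in $\mathbb C(M)$.
Shrink $U_n,U_{n-1},\dots,U_1$ in turn, so that $x_1,\dots,x_k$ are \'etale coordinates on $U_k$, the form $\Omega$ has no zeros on $U_n$, and the $U_k$ form a tower. This is possible by generic smoothness.
Put $\theta_k=dx_k$ for $k<n$, and define $\theta_n$ by $\Omega=\theta_1\wedge\dots\wedge\theta_n$.
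The volume is finite because $M$ is compact.
\end{proof}

\subsection{Finite volume gives positive cone angles}\label{subsec_volume}

\begin{lem}\label{lem_cusp}
Let $U\to B$ have finite volume, and let $t$ be a local equation for a puncture of $U_1\to B$.
Over $0<|t|\ll1$ there are lifts $V$ of the zero tangent vectors of $B$, with $V_1=t\partial_t$, and constants $0<\delta<\delta'$, such that
\[
\operatorname{dist}(\operatorname{div}V,[\delta,\delta'])+|\mu|\to0\quad\text{as }t\to0 .
\]
The convergence is uniform on $U$, locally over $B$.
\end{lem}

\begin{proof}
1. We use the extension theorem of Mochizuki~\cite{Mochizuki}, which generalizes that of de Jong--Oort; see also \cite{Saito}.
It concerns a family of smooth pointed hyperbolic curves over the interior of a log regular variety. If the family has stable reduction at the generic points of the boundary, then it extends to a family of stable pointed curves over the whole variety.
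The hypothesis holds when the monodromy acts trivially on the punctures and on the homology modulo $3$.
The total space of the extension is again log regular.

A finite \'etale cover of a family of towers is a family of towers, by Stein factorization.
So we can kill these finite monodromies starting from the top, and then extend starting from the bottom.
This gives compatible finite \'etale covers of the $U_k$, which sit in a sequence of families of stable pointed curves
\[
\overline U_n\to\dots\to\overline U_1\to\overline U_0,
\]
where $\overline U_0$ is the cover of $B$.
It suffices to construct $V$ on these covers.
Indeed, averaging over the sheets then gives a lift on $U$, and $d_k,\mu_k$ are replaced by their averages.
So we assume $U_k\subset\overline U_k$.

2. For $x\in\overline U_k$, let $\mathcal M_x$ be the monoid of holomorphic germs at $x$ which have no zeros on $U_k$.
We construct the $V_k$ inductively, so that two conditions hold at every $x$ with $t(x)=0$.
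\begin{itemize}
\item[(a)] For $f\in\mathcal M_x$, the function $V_k(\log f)$ is bounded near $x$, and all its limit values at $x$ are real and non-negative.
\item[(b)] For a local generator $\vartheta$ of the logarithmic $1$-forms relative to $\overline U_{k-1}$, we have $|L_{V_k}\vartheta|/|\vartheta|\to0$ at $x$.
\end{itemize}
Applying (a) to a unit and its inverse shows that $V_k(h)\to0$ for every holomorphic germ $h$. In particular, (b) does not depend on the choice of $\vartheta$.
The field $V_1=t\partial_t$ satisfies both conditions.

Given $V_k$, cover $\overline U_{k+1}$ by charts of two kinds.
A chart of the first kind is a product with a disk, with a coordinate $w$ which is a unit or vanishes exactly on a marked section. Here we lift $V_k$ by setting $V(\log w)=0$.
A chart of the second kind has the form $\{ww'=f,\ |w|,|w'|<\frac12\}$, where $f$ is a function on the base without zeros on $U_k$. Here we set
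\[
V(\log w)=\frac{\log|w|}{\log|f|}\,V_k(\log f),\qquad V(\log w')=\frac{\log|w'|}{\log|f|}\,V_k(\log f).
\]

Let $x$ be a point of a chart with $t(x)=0$.
If $w(x)\neq0$, then $V(\log w)\to0$ at $x$. For the second kind, this holds because either $f(x)=0$ or $f$ is a unit. The same is true for $w'$.
Hence $V(w)\to0$ and $V(w')\to0$ in all cases, and so $V(h)\to0$ for all holomorphic germs $h$.
The monoid $\mathcal M_x$ is generated by units, by $w$ and $w'$, and by the monoid of the base. So the local lift satisfies (a).
It satisfies (b) because $L_V\,d\log w$ is the fiberwise differential of $V(\log w)$, and $V_k(\log f)/\log|f|\to0$.

Two local lifts differ by $o(1)\,w\partial_w$ at $x$.
At a smooth point of the fiber this holds because $V(\log w)\to0$ for both. At a node it holds because $w,w'$ are unique up to order and units.
Hence (a) and (b) are preserved when we patch the local lifts with a smooth partition of unity on $\overline U_{k+1}$. This defines $V_{k+1}$.

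3. Near $x\in\overline U_n$ write $\Omega=g\,\vartheta_1\wedge\dots\wedge\vartheta_n$, with $\vartheta_k$ as in (b). Then
\[
|\mu|\to0,\qquad\operatorname{div}V=V(\log g)+o(1).
\]
A square integrable form of top degree has no poles. So finite volume implies that $g$ vanishes along every boundary divisor.
Since $\overline U_n$ is normal, $g\in\mathcal M_x$, and $g^N/t\in\mathcal M_x$ for some $N$.
By (a), and since $V(\log t)=1$, the limit values of $V(\log g)$ are bounded, real, and at least $1/N$.
The lemma follows because $\overline U_n$ is proper over $B$.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec_proof}

We use induction on $n$.
For $n=0$, take $\mathbb K\in\Perf(\mathbb K)$ to be stable with phase $0$ and mass $1$.

Let $n>0$. The theorem for the family $U\to U_1$ gives a holomorphic family $\sigma_x$ on the categories $\C_x=\F(U_x)$, with central charges $Z_x=\int\theta_2\wedge\dots\wedge\theta_n$.
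On $S=(U_1)_b$, write $\theta_1=dz$ and put $\omega=Z_x\,dz$.

\medskip
\textit{1. The form $\omega$ is admissible.}
Near a puncture write $\theta_1=h\,ds$ with $s=\log t$, so that $Z_s=hZ_x$.
Take $V$ as in Lemma~\ref{lem_cusp}. Then $d_1=\partial_s\log h$ and $\mu_1=0$, so
\[
\frac{Z_s'(X)}{Z_s(X)}=d_1+\frac{V_1Z(X)}{Z_x(X)} .
\]
Over a point $x$, the fields $V_k$ with $k\ge1$ form a lift of $V_1(x)$ for the family $U\to U_1$. Its divergence is $\operatorname{div}V-d_1$.
Fix $\eta>0$, let $t$ be small, and let $X$ be $\sigma_x$-semistable.
By statement~3 for $U\to U_1$, the ratio $Z_s'(X)/Z_s(X)$ lies in every closed disk which contains the $\eta$-neighborhood of $[\delta,\delta']$.
A compact convex set is the intersection of the disks containing it. So \eqref{eq_cone} holds, locally uniformly in $b$.

\medskip
\textit{2. Statements 1 and 2.}
Put $\sigma_b=\sigma(\omega)$, using Theorem~\ref{thm_integration} and \eqref{eq_leray}.
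The central charge of $\gamma\otimes X$ is $\int_\gamma Z_x(X)\,\theta_1$. By Fubini's theorem, this is the period of $\Omega$ over its class.
The family $\sigma_b$ is continuous.
These integrals converge locally uniformly in $b$ by \eqref{eq_decay}, so $Z_b$ is holomorphic, and hence so is $\sigma_b$.

\medskip
\textit{3. Statement 3.}
Let $V$ be a lift of $\xi$ as in the statement, and consider the form
\[
\alpha=L_{V_1}\omega=(V_1Z+d_1Z)\,dz+\mu_1Z\,d\bar z
\]
on $S$. Locally $\alpha=d(V_1\Pi)$, where $\Pi$ is a fiberwise primitive of $\omega$, so $\alpha$ is closed.
Near a puncture, take the primitive $\Pi$ of Subsection~\ref{subsec_cones}.
Along rays, both $\Pi$ and $t\partial_t\Pi$ tend to zero, locally uniformly in $b$.
By Cauchy's estimate and the boundedness of $V_1(\log t)$, so does $V_1\Pi$.
Hence the periods of $\alpha$ are given by $\xi Z$.

Fix $x\in S$. The induced lift of $V_1(x)$ for $U\to U_1$ satisfies the hypothesis of statement~3 with center $c-d_1(x)$ and any radius greater than $\rho-|\mu_1(x)|$.
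By induction, every $\sigma_x$-semistable $X$ therefore satisfies
\[
\bigl|(V_1Z+d_1Z-cZ)(X)\bigr|+\bigl|\mu_1Z(X)\bigr|\le\rho\,|Z_x(X)| .
\]
This is the hypothesis of Proposition~\ref{prop_calibration} for the form $(\alpha-c\omega)/\rho$.
We conclude that $|\xi Z(E)-cZ_b(E)|\le\rho\,m(E)$ for all $E$. This completes the induction. \qed

\section{Open problems and further directions}

\subsection*{Filling in the divisor}

Theorem~\ref{thm_erasing} fills in points of a curve. For a Calabi--Yau manifold $M$, one would like to fill in the divisor $M\setminus U$ in the same way.
This requires a comparison with Floer theory, which we have not attempted.

\begin{problem}
Identify $\F(U)$ with the wrapped Fukaya category of $U$, and carry the stability structure over to the Fukaya category of $M$ by semistable reduction.
\end{problem}

\subsection*{The whole space of stability structures}

For curves, \cite{HKK} describes entire components of the space of stability structures.
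For $n>1$ the components found here have dimension $\operatorname{rk}H_n^{\BM}(U)$, and one expects holomorphic volume forms to fill only a proper subset.
The non-holomorphic families of Section~\ref{sec_integration} suggest that the remaining directions come from closed complex forms, as in Kontsevich's proposal~\cite{Siegel}.

\begin{problem}
Describe the component of $\Stab(\F(U))$ containing $\sigma_b$ in terms of closed forms, and decide whether the currents of Corollary~\ref{cor_networks} can be replaced by finite networks representing the objects themselves.
\end{problem}

\end{document}
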